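\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand\ge{\geqslant}\renewcommand\le{\leqslant}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cQ{\mathcal Q}
\def\e{\varepsilon}
\def\poly{\operatorname{poly}}\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}

\title[Analytic parametrizations]{Analytic parametrizations of semialgebraic sets and the Yomdin--Gromov constant of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset[0,1]^n$ be a semialgebraic set of dimension $\mu$ defined by integer polynomials of total degree $\beta$ and height $H$, and put $m=\min(\mu,n-1)$. We cover $X$ by $\poly_n(\beta)(\log\log H)^m$ charts which satisfy the estimates of the Yomdin--Gromov algebraic lemma for derivatives of all orders. Thus the factor $r^\mu$ in the theorem of Binyamini and Novikov can be replaced by a factor independent of the smoothness order $r$. The exponent $m$ is optimal, and a similar bound holds for real coefficients.

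For curves we obtain bounds that are optimal in the degree as well. Up to constants depending only on $n$, the number of $C^r$-charts needed in the worst case is $\beta^n\log r$ when $r\ge\log^2\beta$, and the number of analytic charts is $\beta^n\log\log H$ when $\log H$ exceeds a constant multiple of $\beta$.
\end{abstract}
\maketitle

\section{Introduction}

We begin by recalling the algebraic lemma and the known estimates for its constant. We then state our upper bounds, first in arbitrary dimension and then for curves, followed by the lower bounds and the question that remains open.

\subsection{Smooth parametrizations}

Throughout the paper $X$ is a set of the form
\begin{equation}\label{eq:X}
  X=\{x\in[0,1]^n:\ p_j(x)=0\text{ for }j\in J_0,\quad p_j(x)<0\text{ for }j\in J_1\},
\end{equation}
where $\deg p_j\le d_j$, $d_j\ge1$ and $\sum d_j\le\beta$, with $\beta\ge2$. We put
\[
  \mu:=\dim X,\qquad m:=\min(\mu,n-1).
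\]
For $r\in\N\cup\{\infty\}$, a \emph{$C^r$-chart} is a $C^r$ map $\phi:(0,1)^\mu\to X$ whose coordinates satisfy $|D^\alpha\phi_i|\le\alpha!$ for all $|\alpha|\le r$. For $r=\infty$ such a map is real-analytic, and we call it an \emph{analytic chart}. Let $N_r(X)$ be the least number of $C^r$-charts whose images cover $X$. It is non-decreasing in $r$.

The algebraic lemma of Yomdin and Gromov \cite{yomdin,gromov} bounds $N_r(X)$, for finite $r$, in terms of $n,\beta,r$. Binyamini and Novikov introduced complex cells and used them to make this bound polynomial.

\begin{Thm*}[{\cite[Theorem~1]{bn}}]
For every $r\in\N$ we have $N_r(X)\le\poly_n(\beta)\cdot r^\mu$.
\end{Thm*}

Polynomial dependence on $r$ is also known for power-subanalytic sets \cite{cpw,vanhille}, and in certain sharply o-minimal structures \cite{bcn-cells,carmon}. All of these bounds tend to infinity with $r$.

\subsection{Analytic parametrizations}

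For a fixed $X$ the number $N_\infty(X)$ is finite by resolution of singularities, see \cite{jmt}. It is not bounded in terms of $n$ and $\beta$. For the hyperbola $xy=\e$, the number of analytic charts has order $\log|\log\e|$ \cite[\S1.2.1]{bn}. Our first result shows that this example describes the general situation, and that the dependence on the degree remains polynomial.

\begin{Thm}\label{thm:height}
Suppose that the $p_j$ have integer coefficients of absolute value at most $H$, where $H\ge16$. Then
\[
  N_\infty(X)\le\poly_n(\beta)\cdot(\log\log H)^m .
\]
The charts can be taken semialgebraic.
\end{Thm}

In particular, if $H\le\exp\exp\poly_n(\beta)$ then a single collection of $\poly_n(\beta)$ charts satisfies the conclusion of the algebraic lemma for every $r$.

For real coefficients the height is replaced by a condition number. We refer to the data $n,J_0,J_1,(d_j)$ as the \emph{shape} of \eqref{eq:X}. We write $a$ for the vector of coefficients of the $p_j$, and $X_a$ for the corresponding set.

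\begin{Thm}\label{thm:real}
For every shape there is a finite set $\cQ\subset\Z[a]$, containing $1$ and consisting of polynomials of degree and bit size at most $\exp\poly_n(\beta)$, with the following property. For a real vector $a$ put
\[
  \kappa(a):=16+|a|+\max\{|Q(a)|^{-1}:Q\in\cQ,\ Q(a)\ne0\}.
\]
Then $X_a$ is covered by $\poly_n(\beta)(\log\log\kappa(a))^m$ semialgebraic analytic charts.
\end{Thm}

If $a$ is integral then $\kappa(a)\le H+17$, so Theorem~\ref{thm:height} is a special case.

\begin{Cor}\label{cor:family}
Let $\{X_c\subset[0,1]^n\}_{c\in[0,1]^k}$ be a semialgebraic family of sets of dimension at most $\mu$. There are a proper algebraic subset $S\subset\R^k$ and a constant $C$ such that, whenever $\dist(c,S)\ge\delta$ and $\delta\le1/16$, the set $X_c$ is covered by $C(\log\log1/\delta)^m$ analytic charts.
\end{Cor}

The closest earlier result is due to Cluckers, Friedland and Yomdin \cite[Theorem~1.5]{cfy}. They obtain $C(\log1/\delta)^\mu$ charts with $S$ subanalytic, and ask whether $S$ can be taken semialgebraic. (Their a-charts are obtained from ours by a bounded subdivision.) The gain of a logarithm requires charts of unbounded valency, as the hyperbola already shows; see \cite[\S1.2.1]{bn}. Accordingly, and in contrast with \cite{bn}, we do not assert a polynomial bound for the complexity of the charts.

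\subsection{Curves}

Binyamini, Cluckers and Novikov \cite[Lemma~9 and Proposition~10]{bcn-curves} cover a plane curve of degree $d$ by $d^2\poly(r)$ $C^r$-charts. We keep the optimal power of the degree, in every ambient dimension, and reduce the dependence on $r$ to a logarithm.

\begin{Thm}\label{thm:curves}
Let $n\ge2$ and $\mu=1$. Then for every $r\in\N$
\[
  N_r(X)=O_n(\beta^n\log 2r).
\]
If the $p_j$ have integer coefficients bounded by $H\ge16$ then
\[
  N_\infty(X)=O_n\big(\beta^n\log(\beta\log H)\big).
\]
\end{Thm}

The charts in Theorem~\ref{thm:curves} come from uniformization, and need not be semialgebraic.

\subsection{Lower bounds}

\begin{Thm}\label{thm:lower}
Let $n\ge2$ and $1\le\mu\le n$. There are constants $c,C>0$ depending only on $n$ such that the following hold for $\beta\ge C$.
\begin{enumerate}
\item For every $r\in\N$ there is a set \eqref{eq:X} of dimension $\mu$ with
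\[
  N_r(X)\ge c\,\beta^n\big(\log(2+r/\log\beta)\big)^m .
\]
\item For every $H\ge e^{C\beta}$ there is a set \eqref{eq:X} of dimension $\mu$, with integer coefficients bounded by $H$, such that
\[
  N_\infty(X)\ge c\,\beta^n(\log\log H)^m .
\]
\end{enumerate}
\end{Thm}

Thus the dependence on $H$ in Theorem~\ref{thm:height} is optimal in every dimension. For curves and $\beta\ge C$, Theorems~\ref{thm:curves} and~\ref{thm:lower} give
\begin{align*}
  \max_X N_r(X)&=\Theta_n(\beta^n\log r)&&\text{for }r\ge\log^2\beta,\\
  \max_X N_\infty(X)&=\Theta_n(\beta^n\log\log H)&&\text{for }H\ge e^{C\beta}.
\end{align*}
For smaller $r$ the upper and lower bounds differ by a factor $O_n(\log\log\beta)$ at most.

One would like to have the bounds $O_n(\beta^n(\log2r)^m)$ and $O_n(\beta^n(\log(\beta\log H))^m)$ for all $\mu$. We have been able neither to prove nor to disprove them for $\mu\ge2$. In those dimensions the degree of the polynomial in Theorem~\ref{thm:height} is inherited from \cite{bn}, and is not explicit.

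\subsection{Overview of the proofs}

The proof of Theorem~\ref{thm:real} starts from the Cellular Parametrization Theorem of \cite{bn}. In \S\ref{sec:products} we replace the complex cells, whose annuli have varying moduli, by direct products of discs and annuli. This is a polynomially effective relative of the rectilinear preparation used in \cite{cfy}. The existence of such a cover is a first-order condition with few quantifier alternations. In \S\ref{sec:analytic} we deduce from this that the annuli can be chosen with logarithmic width at most $\exp(\poly_n(\beta))\log\kappa$. An annulus of width $W$ costs about $\log W$ analytic charts, so the exponential factor does no harm.

For curves (\S\ref{sec:curves}) we do not use cells. We apply the thick--thin decomposition to the punctured complex curve, and count by Gauss--Bonnet. The idea of measuring parametrizations by the hyperbolic metric is taken from \cite{bn}. The lower bounds (\S\ref{sec:lower}) rest on Harnack's inequality.

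\subsection{A remark on notation}

The symbols $O_n$, $\Theta_n$ and $\poly_n$ hide constants and polynomials that depend only on $n$. Vectors carry the maximum norm, and $D(R)=\{|z|<R\}\subset\C$. For $U\subset\C^k$ we write $\R_+U:=U\cap(0,\infty)^k$.

We use the following remark without further mention. If $\phi:(0,1)^\mu\to X$ satisfies $|D^\alpha\phi_i|\le R\,\alpha!$ for $1\le|\alpha|\le r$, with $R\ge1$, then its image is covered by $O_\mu(R^\mu)$ $C^r$-charts. Indeed, restrict $\phi$ to overlapping cubes of side $1/R$ and rescale. A chart in fewer than $\mu$ variables is completed by dummy variables.

\section{Products of discs and annuli}\label{sec:products}

\subsection{Product covers}

\begin{Def}
A \emph{product cell} is a set $\cB=F_1\times\dots\times F_k$, where each factor is the disc $\{|w|\le1\}$ or an annulus $\{e^{-W}\le|w|\le1\}$ of \emph{width} $W\in[0,\infty)$. For $0<\eta\le1$ its extension $\cB^{[\eta]}$ is obtained by replacing these factors by $\{|w|<e^\eta\}$ and $\{e^{-W-\eta}<|w|<e^\eta\}$ respectively.

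A \emph{product chart} of \emph{margin} $\eta$ for a set $Z\subset[0,1]^\ell$ is a holomorphic map $f:\cB^{[\eta]}\to D(R)^\ell$ with $f(\R_+\cB^{[\eta]})\subset Z$. Here $R$ is a sufficiently large universal integer. A \emph{product cover} of $Z$ is a finite collection of product charts such that the sets $f(\R_+\cB)$ cover $Z$.
\end{Def}

We say that a semialgebraic set has \emph{complexity $B$} if it is a union of at most $B$ sets, each given by at most $B$ sign conditions on real polynomials of degree at most $B$. The complexity of a map is that of its graph, with $\C$ identified with $\R^2$. When the total number of variables is bounded, first-order constructions and passage to connected components increase the complexity only polynomially \cite[Chapters~14 and~16]{bpr}.

The goal of this section is the following.

\begin{Prop}\label{prop:product}
The set $X$ has a product cover whose size, complexity and inverse margin are $\poly_n(\beta)$. Each cell has at most $\mu$ factors, and at most $m$ of them are annuli.
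\end{Prop}

\subsection{Monomial cells}

After the fibers that are points have been deleted and the coordinates reordered, a real monomial cell in the sense of \cite[\S6.2]{bn} has the form
\[
  \cC=\{(z,y)\in(\C^*)^k\times\C^{k'}:\ \lambda_j(-\log|z|)>0\ \ (j\le N),\quad |y_i|<c_i|z^{\alpha_i}|\ \ (i\le k')\}.
\]
Here $N\le2k$, $c_i>0$ and $\alpha_i\in\Z^k$. The $\lambda_j$ are affine functions on $\R^k$ whose linear parts $\lambda_j^0$ have integer coefficients and span the dual space. We call the entries of the $\lambda_j^0$ and $\alpha_i$ the \emph{exponents} of $\cC$. The extension $\cC^{1/2}$ is defined by $\lambda_j>-\log2$ and $|y_i|<2c_i|z^{\alpha_i}|$. The set $\R_+\cC^{1/2}$ is connected.

We use the real algebraic Cellular Parametrization Theorem \cite[Theorem~8]{bn} for a polydisc, followed by the passage to monomial cells \cite[\S6.2]{bn}. The bound on the exponents is part of the monomialization lemma \cite[\S2.5]{bn}. After a translation these results read as follows.

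\begin{Fact}\label{fact:cpt}
Let at most $B$ real polynomials $P_i$ of degree at most $B$ in $\ell$ variables be given. There are $\poly_\ell(B)$ monomial cells $\cC$, with $k+k'\le\ell$ and exponents bounded by $\poly_\ell(B)$, and holomorphic maps $f:\cC^{1/2}\to D(R_0)^\ell$, with $R_0$ universal, such that:
\begin{enumerate}
\item each $f$ is real on $\R_+\cC^{1/2}$, has finite fibers, and is algebraic of degree $\poly_\ell(B)$;
\item each $P_i\circ f$ vanishes either identically or nowhere on $\cC^{1/2}$;
\item the sets $f(\R_+\cC)$ cover $[0,1]^\ell$.
\end{enumerate}
\end{Fact}

These maps also have complexity $\poly_\ell(B)$ in our sense. To see this, let $G(\zeta,v)$ be the minimal polynomial of a coordinate $v=f_i(\zeta)$. By the implicit function theorem, the graph of $f_i$ is the closure in $\cC^{1/2}\times\C$ of a union of connected components of $\{G=0,\ \partial_vG\ne0\}\cap(\cC^{1/2}\times\C)$.

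\subsection{Covering a polyhedron}

\begin{Lem}\label{lem:polyhedron}
Let $\Pi=\{t\in\R^k:\lambda_1(t),\dots,\lambda_N(t)\ge0\}$ be a polyhedron containing no line. Suppose that the linear parts $\lambda_j^0$ have integer coefficients bounded by $B\ge1$, and put $E:=k!B^k$. Then $\Pi$ is a union of $\poly_{k,N}(B)$ sets
\begin{equation}\label{eq:zonotope}
  v+I_1e_1+\dots+I_se_s,\qquad s\le\dim\Pi,\quad e_i\in\Z^k,\quad|e_i|\le E,
\end{equation}
where each $I_i$ is an interval $[0,W_i]$ or $[0,\infty)$.
\end{Lem}

\begin{proof}
Cramer's rule gives the following alternative for any set $J$ of indices. Either there is a non-zero $e\in\Z^k$ with $|e|\le E$ and $\lambda_j^0(e)\ge0$ for all $j\in J$, or the polyhedron $\{y:\lambda_j^0(y)\ge-1,\ j\in J\}$ is contained in $\{|y|\le E\}$.

We argue by induction on $\dim\Pi$, the case of a point being trivial. Suppose first that $\Pi$ is unbounded. Then the first alternative holds with $J$ the set of all indices. Since $\Pi$ contains no line, a point of $\Pi$ moving in the direction $-e$ leaves $\Pi$ through a face $F_j=\Pi\cap\{\lambda_j=0\}$ with $\lambda_j^0(e)>0$. Hence $\Pi$ is the union of the sets $F_j+[0,\infty)e$ over such $j$. As $e$ is transversal to $F_j$ we have $\dim F_j<\dim\Pi$, and we apply the inductive hypothesis to $F_j$.

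Suppose now that $\Pi$ has diameter $0<L<\infty$, and put $K:=9kBE^2$. Cover $\Pi$ by $O_k(K^k)$ cubes $Q=\{|t-t_0|\le L/K\}$ with centers $t_0\in\Pi$. Fix one of them, and let $J$ be the set of $j$ with $\lambda_j(t_0)\le L/(3E)$. Choose $t_1\in\Pi$ with $|t_1-t_0|\ge L/2$. The vector $y=3E(t_1-t_0)/L$ satisfies $|y|>E$, and $\lambda_j^0(y)\ge-1$ for $j\in J$. So the first alternative holds for $J$, and gives a vector $e$. We claim that
\begin{equation}\label{eq:slide}
  (\Pi\cap Q)+[0,2L/K]\,e\subset\Pi .
\end{equation}
For $j\in J$ the function $\lambda_j$ does not decrease in the direction $e$. For $j\notin J$, note that the left hand side lies within distance $3EL/K$ of $t_0$. On it $\lambda_j$ differs from $\lambda_j(t_0)$ by at most $3kBEL/K=L/(3E)$, and is therefore non-negative. This proves \eqref{eq:slide}.

A point of $\Pi\cap Q$ moving with velocity $-e$ leaves $\Pi\cap Q$ in time at most $2L/K$. It does so through a face $F$ cut out by one of the $N+2k$ defining functions of $\Pi\cap Q$, whose linear part is positive on $e$. The sets $F+[0,2L/K]e$ therefore cover $\Pi\cap Q$. By \eqref{eq:slide} they lie in $\Pi$, and so $\dim F<\dim\Pi$. Each $F$ is defined by $N+2k+1$ inequalities with the same bound $B$, and the inductive hypothesis applies.
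\end{proof}

\subsection{Proof of Proposition~\ref{prop:product}}

We first show that every $Z\subset[0,1]^\ell$ of complexity $B$ has a product cover whose size, complexity and inverse margin are $\poly_\ell(B)$, and whose cells have at most $\dim Z$ factors.

Apply Fact~\ref{fact:cpt} to the polynomials defining $Z$. Their signs are constant on each $f(\R_+\cC^{1/2})$, so this set is either contained in $Z$ or disjoint from it. Keep the cells of the first kind. They satisfy $k+k'\le\dim Z$, because $f$ has finite fibers.

For such a cell apply Lemma~\ref{lem:polyhedron} to $\Pi=\{\lambda_j\ge0\}$. For each set \eqref{eq:zonotope} consider the monomial map
\[
  (w,w')\mapsto(z,y),\qquad z_l=e^{-v_l}\prod_{i=1}^sw_i^{e_{il}},\qquad y_i=c_iz^{\alpha_i}w_i' .
\]
Here $-\log|w_i|$ ranges over $I_i$, and $w_i'$ over the unit disc. The images of the positive real parts cover $\R_+\cC$. Now let $-\log|w_i|$ range over the open $\eta$-neighborhood of $I_i$, and let $|w_i'|<e^\eta$. For a suitable $\eta<\log2$ with $1/\eta=\poly_\ell(B)$ we still have $\lambda_j(-\log|z|)>-\log2$. The map then takes values in $\cC^{1/2}$, and sends positive points to positive points. We compose it with $f$.

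If $I_i=[0,\infty)$ then $w_i$ ranges over a punctured disc. The composition is bounded, so it extends holomorphically to the full disc. We thus obtain product charts with $s+k'\le\dim Z$ factors and of polynomial complexity, as claimed.

If $\mu<n$ we take $Z=X$. Suppose that $\mu=n$, and write $x=(x',x_n)$. Let $Y\subset[0,1]^{n+1}$ be the set of $(x',g,h)$ such that the interval $(g,h)$ is a connected component of the interior of the fiber $X_{x'}\subset\R$. Let $X'$ be the set of points of $X$ that are not interior points of their fiber. Both sets have complexity $\poly_n(\beta)$. Both have finite fibers over $x'$, so their dimension is at most $n-1$.

Take product covers of $X'$ and $Y$. Each chart $(x',g,h)$ of $Y$ gives two charts of $X$ with one more disc factor $w$, namely
\[
  \big(x',\,g+\tfrac w2(h-g)\big)\qquad\text{and}\qquad\big(x',\,h+\tfrac w2(g-h)\big).
\]
These are bounded by $3R_0$, and map the positive part of the extension into $X$ since $e^\eta<2$. Together with the charts of $X'$ they cover $X$, and each has at most $n-1$ annulus factors. \qed

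\section{Analytic parametrization results}\label{sec:analytic}

\subsection{Bounding the widths}

We need quantifier elimination in the following form.

\begin{Fact}[{\cite[Theorem~14.16]{bpr}}]\label{fact:qe}
Consider a prenex formula with $\ell$ free variables and $\omega$ blocks of quantifiers, of sizes $k_1,\dots,k_\omega$. Suppose that its polynomials have degree at most $d\ge2$ and integer coefficients of bit size at most $\tau$. Then it is equivalent to a quantifier-free formula whose polynomials have degree at most $d^{O(k_1)\cdots O(k_\omega)}$ and integer coefficients of bit size at most $\tau d^{O(k_1)\cdots O(k_\omega)O(\ell)}$. If the total number of variables is fixed, the number of these polynomials is polynomial in $d$ and in the number of the original ones.
\end{Fact}

\begin{Prop}\label{prop:widths}
For every shape there is a set $\cQ$ as in Theorem~\ref{thm:real} such that, for every $a$, the cover of $X_a$ in Proposition~\ref{prop:product} can be chosen with all widths at most $\exp(\poly_n(\beta))\log\kappa(a)$.
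\end{Prop}

\begin{proof}
Fix an integer $B=\poly_n(\beta)$ that bounds the size and complexity in Proposition~\ref{prop:product}, and such that the margin can be taken to be $\eta=\log(1+1/B)$. The \emph{template} of a cover is the following discrete information: the number of charts, the types of the factors of each cell, and the Boolean combination of sign conditions that describes each graph. There are finitely many templates. A cover with a given template $\theta$ is specified by a vector $b$ of $\poly_n(\beta)$ real numbers. These are the coefficients of the polynomials describing the graphs, and the inner radii $\rho\in(0,1]$ of the annuli.

Let $\Phi_\theta(a,\Lambda)$ be the assertion that there exists $b$ such that:
\begin{enumerate}
\item each of the sets described by $b$ is the graph of a holomorphic map $f:\cB^{[\eta]}\to D(R)^n$, and $f(\R_+\cB^{[\eta]})\subset X_a$;
\item every point of $X_a$ lies in one of the sets $f(\R_+\cB)$;
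\item every inner radius satisfies $\Lambda\rho\ge1$.
\end{enumerate}
For a single chart, condition (1) is a first-order formula with $O_n(1)$ quantified variables and a bounded number of alternations. (Holomorphy is expressed as complex differentiability at every point.) Condition (2) has the form $\forall x\,\exists w$. The prefixes belonging to different charts can be merged block by block. So $\Phi_\theta$ has a prenex form with a bounded number of blocks. The sizes of the blocks, the number of free variables, the degrees and the bit sizes are all $\poly_n(\beta)$.

By Fact~\ref{fact:qe}, $\Phi_\theta$ is equivalent to a Boolean combination of sign conditions on polynomials
\[
  P(a,\Lambda)=\sum_sQ_s(a)\Lambda^s\in\Z[a,\Lambda]
\]
of degree and bit size at most $E=\exp\poly_n(\beta)$. Let $\cQ$ consist of $1$ and all the $Q_s$, for all $P$ and all $\theta$.

Fix $a$, and let $\theta$ be the template of a cover of $X_a$ given by Proposition~\ref{prop:product}. Then $\Phi_\theta(a,\Lambda)$ holds for all sufficiently large $\Lambda$. If $P(a,\cdot)$ is not identically zero then its leading coefficient is at least $1/\kappa(a)$ in absolute value. By Cauchy's bound its roots are then smaller than
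\[
  \Lambda_0:=2+\kappa(a)\max_{Q\in\cQ}|Q(a)|.
\]
Thus the signs of all the $P(a,\cdot)$ are constant on $[\Lambda_0,\infty)$, and $\Phi_\theta(a,\Lambda_0)$ holds. This gives a cover of $X_a$ with the template $\theta$ and with widths at most $\log\Lambda_0$. Finally $|Q(a)|\le2^E(E+1)^{\poly_n(\beta)}(1+|a|)^E$, so $\log\Lambda_0\le\exp(\poly_n(\beta))\log\kappa(a)$.
\end{proof}

\subsection{From product charts to analytic charts}

\begin{Lem}\label{lem:analytic}
Let $f$ be a product chart for $X$ of margin $\eta$. Suppose that its cell has $k$ disc factors and $k'$ annulus factors of width at most $W$, with $k+k'\le\mu$. Then $f(\R_+\cB)$ is covered by
\[
  O_n\big(\eta^{-k}(\log(2+W/\eta))^{k'}\big)
\]
analytic charts. They are semialgebraic if $f$ is.
\end{Lem}

\begin{proof}
Let $\Omega\subset\C$ be the open $1$-neighborhood of $[0,1]$. For each factor $F$ we construct polynomial maps $\psi:\Omega\to F^{[\eta]}$, positive on $(0,1)$, such that the sets $\psi((0,1))$ cover $\R_+F$. Composing $f$ with products of such maps gives holomorphic maps bounded by $R$ on $\Omega^{k+k'}$. The Cauchy estimates then finish the proof.

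For a disc take $\psi(s)=\frac\eta4(s+\frac j2)$ for the integers $0\le j\le8/\eta$.

For an annulus of width $W$ write $w=e^{-u}$. Given $u_0\in[0,W]$, let
\[
  \rho:=\eta+\min(u_0,W-u_0),\qquad N:=\lceil\rho\rceil,\qquad
  \psi(s):=e^{-u_0}\Big(1+\frac\rho{8N}\big(s-\tfrac12\big)\Big)^N .
\]
Note that $\rho$ is the distance from $u_0$ to the boundary of the strip $-\eta<\Re u<W+\eta$. On $\Omega$ we have $|s-\frac12|<\frac32$, and hence $|\log\psi(s)+u_0|<\rho/4$. So $\psi(\Omega)\subset F^{[\eta]}$. The image of $(0,1)$ contains the points with $|u-u_0|<\rho/24$. Since $\int_0^Wdu_0/\rho=2\log(1+W/2\eta)$, the interval $[0,W]$ is covered by $O(\log(2+W/\eta))$ such intervals.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:real} and Corollary~\ref{cor:family}}

Apply Lemma~\ref{lem:analytic} to each chart of Proposition~\ref{prop:widths}. We have $k'\le m$, $1/\eta=\poly_n(\beta)$ and
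\[
  \log(2+W/\eta)\le\poly_n(\beta)+\log\log\kappa(a).
\]
Since $\log\log\kappa(a)>1$, Theorem~\ref{thm:real} follows.

For the corollary, write the family as a finite union of families of the form \eqref{eq:X}, whose coefficient vectors $a(c)$ are polynomial in $c$. Let $S$ be the union of the zero sets of those polynomials $Q(a(c))$, $Q\in\cQ$, that do not vanish identically. By the \L ojasiewicz inequality there are $C_1,K$ such that $\kappa(a(c))\le C_1\delta^{-K}$ whenever $c\in[0,1]^k$ and $\dist(c,S)\ge\delta$. It remains to apply Theorem~\ref{thm:real}. \qed

\section{Curves}\label{sec:curves}

In this section we prove Theorem~\ref{thm:curves}. We treat each open face of $[0,1]^n$ separately. Passing to a face multiplies $H$ by at most $(\beta+1)^n$, and faces of dimension at most one need $O(\beta)$ charts. So we may assume that $n\ge2$ and that $X$ is defined inside $(0,1)^n$. Then $X$ is a relatively open subset of the real zero set of
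\[
  p:=\sum_{j\in J_0}p_j^2\ge0 .
\]
The isolated points of $X$ are connected components of this zero set. There are $O_n(\beta^n)$ of them by the Milnor--Thom bound \cite[Chapter~7]{bpr}, and we cover them by constant charts.

\subsection{Degree and genus}

Let $\Gamma_1,\Gamma_2,\ldots\subset\P^n(\C)$ be the one-dimensional irreducible components of the Zariski closure of $X$. Each contains an arc of $X$, and is therefore defined over $\R$. Let $g_i$ be the geometric genus of $\Gamma_i$. The next proof uses the deformation to a polar curve that is standard in real algebraic geometry.

\begin{Lem}\label{lem:genus}
We have $\sum\deg\Gamma_i=O_n(\beta^{n-1})$ and $\sum g_i=O_n(\beta^n)$.
\end{Lem}

\begin{proof}
Choose real linear coordinates $(x,z)\in\R\times\R^{n-1}$ such that $x$ is non-constant on each $\Gamma_i$. Then each $\Gamma_i$ contains an arc $z=z(x)$ along which $z(x)$ is an isolated real zero of $p(x,\cdot)$, and hence a strict local minimum.

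Put $D=2\beta$. As $q$ ranges over the forms of degree $D$ on $\P^n$, the sections $\nabla_zq$ generate the bundle $\mathcal O(D-1)^{\oplus(n-1)}$ at every point. By Bertini's theorem there are real polynomials $q_\nu\to p$ of degree $D$ such that $C_\nu:=\{\nabla_zq_\nu=0\}\subset\P^n$ is a smooth complete intersection curve. It is connected, of degree $(D-1)^{n-1}$ and of genus $g=O_n(\beta^n)$. For each $x$ as above, $q_\nu(x,\cdot)$ has local minima converging to $z(x)$.

By the compactness of the space of stable maps \cite[Theorem~1]{fp}, a subsequence of the $C_\nu$ converges to a map $C\to\P^n$ of degree $(D-1)^{n-1}$, where $C$ is a nodal curve of arithmetic genus $g$. Its image contains the arcs, and hence all the $\Gamma_i$. So the $\Gamma_i$ are dominated by distinct components of $C$. The degrees of these components add up to at most $(D-1)^{n-1}$, and their geometric genera to at most $g$.
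\end{proof}

\subsection{The hyperbolic metric}

Let $\Gamma$ be one of the $\Gamma_i$, and let $\tilde\Gamma$ be its normalization. Let $\Sigma\subset\tilde\Gamma$ be the set of zeros and poles of the functions
\begin{equation}\label{eq:functions}
  x_l,\quad x_l-1\quad(l=1,\dots,n),\qquad p_j\quad(j\in J_1).
\end{equation}
None of them vanishes identically on $\Gamma$, so $\#\Sigma=O_n(\beta\deg\Gamma)$. Put $S:=\tilde\Gamma\setminus\Sigma$. Some coordinate is non-constant and omits $0,1,\infty$ on $S$, so $S$ carries a complete metric of curvature $-1$. By Gauss--Bonnet and Lemma~\ref{lem:genus}, the total area of the surfaces $S$, over all $\Gamma$, is $O_n(\beta^n)$.

Complex conjugation is an isometric involution $\sigma$ of $S$. Its fixed set $S(\R)$ is a disjoint union of complete geodesics. The functions \eqref{eq:functions} have constant signs on each of them. So each geodesic maps either into $X$ or into its complement. Let $\gamma\subset S(\R)$ be the union of those that map into $X$. A non-isolated point of $X$ is an endpoint of an arc of $X$, and so lies in the image of one of the sets $\gamma$. It remains to parametrize $\gamma$.

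Each coordinate $x_l$ omits $0$ and $1$ on $S$, and is bounded by $1$ on $\gamma$. Schottky's theorem \cite{ahlfors}, applied on the universal cover, shows that
\begin{equation}\label{eq:schottky}
  |x_l|<R\qquad\text{at all points within distance $2$ of $\gamma$,}
\end{equation}
with $R$ universal. Given $q\in\gamma$, choose the covering map $D(1)\to S$ so that $0$ is sent to $q$ and the real diameter into $\gamma$. Then \eqref{eq:schottky} and the Cauchy estimates give the following.

\begin{Lem}\label{lem:segment}
The image in $X$ of a segment of $\gamma$ of length $2$ is covered by $O(1)$ analytic charts.
\end{Lem}

We recall the thick--thin decomposition \cite[Chapter~4]{buser}. For a sufficiently small universal $\e_0\le1$, the points of $S$ with injectivity radius less than $\e_0$ form $O(\operatorname{area}S)$ components. Each is the image of
\[
  \{0<\Re u<W\}/2\pi i\Z,\qquad 0<W\le\infty,
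\]
under a conformal embedding of $\{-1<\Re u<W+1\}/2\pi i\Z$ in which every circle $\Re u=\mathrm{const}$ has length at most $1$. If $W=\infty$ the component is a \emph{cusp}. Otherwise it is a \emph{collar} of width $W$, and its circles are homotopic to a closed geodesic.

\begin{Lem}\label{lem:thickthin}
The set $X$ is covered by $O_n(\beta^n)$ analytic charts together with $O_n(\beta^n)$ product charts of margin $1$. The cell of each product chart is a single annulus, whose width is the width of a collar.
\end{Lem}

\begin{proof}
Choose a maximal $\e_0$-separated subset of the part of $\gamma$ where the injectivity radius is at least $\e_0$. The balls of radius $\e_0/2$ around its points are embedded and disjoint, so there are $O(\operatorname{area}S)$ of them. The concentric balls of radius $\e_0$ cover this part of $\gamma$. Each is an embedded $\sigma$-invariant disc, and so meets $S(\R)$ in a single diameter. We cover these diameters by Lemma~\ref{lem:segment}.

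Suppose that $\gamma$ meets a thin component. Then $\sigma$ acts on this component as an antiholomorphic involution with fixed points, so it is either $u\mapsto W-\bar u$ or $u\mapsto\bar u+i\theta$. In the first case the fixed set is one circle, and Lemma~\ref{lem:segment} applies. In the second case it consists of two segments $\Im u=\mathrm{const}$.

Consider one such segment lying in $\gamma$, and normalize it to $\Im u=0$. By analytic continuation it lies in $\gamma$ for all $-1<u<W+1$. Every point of the extended annulus is within distance $1$ of this longer segment, so \eqref{eq:schottky} applies there. Thus the coordinates $x_l$, as functions of $w=e^{-u}$, form a product chart of margin $1$. For a cusp the singularity at $w=0$ is removable, and Lemma~\ref{lem:analytic} turns the chart into $O(1)$ analytic charts.
\end{proof}

\subsection{Long annuli}

The middle part of an annulus is handled by a power substitution, as in \cite{bn,cpw}.

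\begin{Lem}\label{lem:long}
Let $f$ be a product chart of margin $1$ whose cell $\cB$ is a single annulus. Then $f(\R_+\cB)$ is covered by $O_n(\log2r)$ $C^r$-charts, regardless of the width $W$.
\end{Lem}

\begin{proof}
Put $T:=2r+4$ and $w=e^{-u}$. If $W\le2T$ we use Lemma~\ref{lem:analytic}. Otherwise the same lemma covers $0\le u\le T$ and $W-T\le u\le W$. By the symmetry $u\mapsto W-u$ it remains to cover $T\le u\le W/2$. Substitute
\[
  w=e^{1-T}s^r,\qquad s_0<s<1,
\]
where $s_0$ corresponds to $w=e^{-W/2-1}$.

Let $F=\sum c_kw^k$ be a coordinate of $f$. Then $|c_k|\le R$ and $|c_{-k}|\le Re^{-kW}$ for $k\ge0$. Fix $s\in(s_0,1)$, let $|s'-s|\le s/2$, and let $w,w'$ be the corresponding points. Since $w^2\ge e^{-W-2}$, we have
\[
  |w'|\le2^rw\le\tfrac12,\qquad e^{-W}/|w'|\le e^22^rw\le\tfrac12 .
\]
Hence $w'$ lies in the annulus, and
\[
  |F(w')-c_0|\le2R\big(|w'|+e^{-W}/|w'|\big)\le17R\,2^re^{1-T}s^r .
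\]
For $1\le k\le r$ the Cauchy estimate now gives
\[
  \frac{|\partial_s^kF|}{k!}\le17R\,2^re^{1-T}s^r(2/s)^k\le17R\,4^re^{1-T}\le R .
\]
An affine map from $(0,1)$ onto $(s_0,1)$ preserves this bound.
\end{proof}

Lemmas~\ref{lem:thickthin} and~\ref{lem:long} prove the first estimate of Theorem~\ref{thm:curves}.

\subsection{The width of a collar}

The second estimate follows from Lemmas~\ref{lem:thickthin} and~\ref{lem:analytic} and the next lemma.

\begin{Lem}
If the $p_j$ have integer coefficients bounded by $H$ then every collar of $S$ has width $W\le\poly_n(\beta)\log H$.
\end{Lem}

\begin{proof}
Call an integer polynomial \emph{small} if it has degree $\poly_n(\beta)$ and bit size $\poly_n(\beta)\log H$. Products of $\poly_n(\beta)$ small polynomials are small. So are factors and discriminants of small polynomials.

Let $x$ be a coordinate that is non-constant on $\Gamma$, and let $y$ be one of the functions \eqref{eq:functions}. The image of $X$ under $(x,y)$ has empty interior in $\R^2$. By Fact~\ref{fact:qe} it lies in the zero set of a non-zero small polynomial. Let $G_y(x,y)$ be a factor of this polynomial that is irreducible over $\Q$ and vanishes on $\Gamma$. It has positive degree in $y$, and $G_y(x,0)\not\equiv0$.

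Let $\Delta(x)$ be the product of $x(x-1)$ with the leading coefficients, the constant terms and the discriminants of all the $G_y$, viewed as polynomials in $y$. Put $\Sigma':=\{\Delta=0\}\cup\{\infty\}$. The polynomial $\Delta$ is non-zero and small. By Mahler's root separation bound \cite{mahler}, distinct points of $\Sigma'$ are at spherical distance at least $H^{-\poly_n(\beta)}$.

Over $\P^1\setminus\Sigma'$ all the functions \eqref{eq:functions} are finite and non-zero, and are locally holomorphic functions of $x$. Hence $S':=\tilde\Gamma\setminus x^{-1}(\Sigma')$ is contained in $S$, and $x:S'\to\P^1\setminus\Sigma'$ is an unramified covering.

The set $S\setminus S'$ has $\poly_n(\beta)$ points. So a collar of width $W$ contains a concentric annulus of width $W'\ge W/\poly_n(\beta)$ that lies in $S'$. Its central circle bounds neither a disc nor a once-punctured disc in $S$, and hence not in $S'$ either. By the Schwarz--Pick lemma this circle has length at most $2\pi^2/W'$ in $S'$. Therefore $S'$ has a closed geodesic of at most this length, and so does $\P^1\setminus\Sigma'$.

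If $W'$ exceeds a universal constant, this geodesic lies in a collar of $\P^1\setminus\Sigma'$ of width at least $cW'$, with $c>0$ universal. That collar separates $\Sigma'$ into two sets with at least two points each. By Teichm\"uller's estimate \cite[Chapter~4]{ahlfors}, one of the two sets has spherical diameter $O(e^{-cW'/2})$. Comparing with the separation bound gives $W'\le\poly_n(\beta)\log H$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. All constants depend only on $n$.

\subsection{The examples}

Put $b:=\lfloor\beta/2n\rfloor$, and let $T$ be the Chebyshev polynomial of degree $b$. Let $Z$ be its set of zeros in $[\frac14,\frac34]$, so that $\#Z=\Theta(b)$. The formula $T(\cos\theta)=\cos b\theta$ gives a constant $c_0>0$ such that the complex discs $|x-\zeta|\le c_0/b$, $\zeta\in Z$, are disjoint, and on each of them
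\begin{equation}\label{eq:cheb}
  |T(x)|\le1,\qquad|T(x)|=\Theta(b|x-\zeta|),\qquad|T'(x)|=O(b).
\end{equation}

We use the two-constants theorem, applied in each variable in turn, in the following form. There is $\theta=\theta(\mu)\in(0,1)$ with the following property. Suppose that $h$ is holomorphic and bounded by $2$ on a polydisc in $\C^\mu$, and bounded by $2\xi\le2$ on a product of radii. Then $|h|\le2\xi^\theta$ on the concentric polydisc of half the size. Fix an integer $K\ge2/\theta$.

Let $N$ be a large integer, and put $\e:=1/N$ and $L:=\log N$. Let $G:=T(x_1)\cdots T(x_{m+1})$, and define $X\subset[0,1]^n$ by
\begin{align*}
  &G=\e,\qquad T(x_i)=0\quad(m+1<i\le n)&&\text{if }\mu<n,\\
  &(G-\e)^2<\e^{2K}&&\text{if }\mu=n.
\end{align*}
The sum of the degrees is at most $\beta$. After clearing denominators the coefficients are integers bounded by $3^\beta N^{O(1)}$. In both cases $|G-\e|\le\e^K$ on $X$.

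Let $A$ be a large constant, and assume that $L\ge2mA^3\log b$. Choose $\zeta\in Z^n$, and choose powers $L_1,\dots,L_m$ of $A$ in the interval $[A\log b,L/2m]$. Put $L_{m+1}:=L-\sum_{i\le m}L_i$, so that $L_{m+1}\ge L/2$. These choices determine a \emph{test point} $x\in X$. For $i\le m+1$ its coordinate $x_i$ is the point near $\zeta_i$ with $T(x_i)=e^{-L_i}$, and $x_i=\zeta_i$ for $i>m+1$. By \eqref{eq:cheb},
\begin{equation}\label{eq:test}
  L_i/2\le-\log|x_i-\zeta_i|\le2L_i\qquad(i\le m+1).
\end{equation}
Near a test point $X$ is a manifold of dimension $\mu$, and $\dim X=\mu$. The number of test points is
\begin{equation}\label{eq:count}
  \Theta\big(\beta^n(\log(L/\log b))^m\big).
\end{equation}

\subsection{A chart contains few test points}

\begin{Lem}\label{lem:few}
If $r\ge(K+7)L$ then the image of a $C^r$-chart of $X$ contains $O(1)$ test points.
\end{Lem}

\begin{proof}
We may assume that $r$ is finite. Let $\phi$ be a chart and let $\phi(t_0)$ be a test point, with data $\zeta$ and $L_i$. Put $\rho_0:=1/(16\mu)$. It suffices to show that $\phi$ takes no other test point as a value on $|t-t_0|<\rho_0/4$.

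Let $B(\rho)$ be the complex polydisc of radius $\rho$ around $t_0$. Let $P$ be the Taylor polynomial of $\phi$ at $t_0$ of degree $r-1$. Its coefficients are bounded by $1$, so $|P|\le2^\mu$ on $B(1/2)$. By Taylor's formula
\begin{equation}\label{eq:taylor}
  |P-\phi|\le(\mu\rho_0)^r\le e^{-r}\qquad\text{on }B(\rho_0)\cap(0,1)^\mu .
\end{equation}
Put $g_i:=P_i-\zeta_i$ for $i\le m+1$. Let $\rho\le\rho_0$ be the largest radius such that all the $g_i$ are bounded by $c_0/2b$ on $B(\rho)$. It is positive by \eqref{eq:test}.

By \eqref{eq:cheb} the function $G(P)-\e$ is bounded by $2$ on $B(\rho)$. By \eqref{eq:cheb} and \eqref{eq:taylor} it is bounded by $\e^K+O(be^{-r})\le2\e^K$ on $B(\rho)\cap(0,1)^\mu$, and this set contains a product of radii. Hence $|G(P)-\e|\le2\e^2<\e$ on $B(\rho/2)$. In particular the $g_i$ have no zeros there.

The functions $-\log|g_i|$ are thus positive and pluriharmonic on $B(\rho/2)$. Harnack's inequality on the complex lines through $t_0$, together with \eqref{eq:test}, gives
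\begin{equation}\label{eq:harnack}
  L_i/6\le-\log|g_i|\le6L_i\qquad\text{on }B(\rho/4).
\end{equation}
Apply the three circles theorem on the same lines, with the radii $\rho/4$, $\rho$ and $1/2$. Since $\rho\le1/16$, the inner radius has weight at least $3/5$. So on $B(\rho)$ we have
\[
  |g_i|\le(2^\mu+1)e^{-L_i/10}<c_0/4b,
\]
provided that $A$ is large. By the maximality of $\rho$ it follows that $\rho=\rho_0$.

Now suppose that $|t-t_0|<\rho_0/4$, and that $\phi(t)$ is a test point with data $\zeta'$ and $L_i'$. Since $r\ge7L$, the estimates \eqref{eq:taylor} and \eqref{eq:harnack} give
\[
  L_i/6-1\le-\log|\phi_i(t)-\zeta_i|\le6L_i+1\qquad(i\le m+1).
\]
Therefore $\zeta_i'=\zeta_i$ for $i\le m+1$, and \eqref{eq:test} gives $1/13\le L_i'/L_i\le13$. For $A>13$ this forces $L_i'=L_i$ for $i\le m$. The coordinates $\phi_i$ with $i>m+1$ take values in a finite set, so they are constant. Hence $\phi(t)=\phi(t_0)$.
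\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

For part (1), suppose first that $r$ exceeds a large constant multiple of $\log\beta$. Take $N=\lfloor e^{r/(K+7)}\rfloor$, and combine \eqref{eq:count} with Lemma~\ref{lem:few}. For smaller $r$ the required bound is $\Theta(\beta^n)$. It is attained by the set
\[
  \{x\in[0,1]^n:\ T(x_i)<0\ \ (i\le\mu),\quad T(x_i)=0\ \ (i>\mu)\},
\]
which has dimension $\mu$ and $\Theta(\beta^n)$ connected components.

For part (2), take $N$ as large as the bound $H$ on the coefficients allows. If $H\ge e^{C\beta}$ with $C$ large, then $L=\Theta(\log H)$ and $L\ge\beta$. Hence $\log(L/\log b)=\Theta(\log\log H)$. The claim follows from \eqref{eq:count} and Lemma~\ref{lem:few} with $r=\infty$. \qed

\end{document}
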